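\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,times,enumerate,booktabs}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\EC}{E_{\mathrm C}}
\newcommand{\EG}{E_{\mathrm G}}
\newcommand{\IC}{\mathrm{IC}}

\begin{document}
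\title{On the entanglement cost of the Ising interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.} We show that the asymptotic entanglement cost of
the two-qubit gate $\e^{\ii\theta Z\otimes Z}$ under local operations and classical
communication is $\frac\pi2|\theta|+O(\theta^2)$ nats. For small $\theta\neq0$ this is
strictly more than the gate can generate, which answers in the negative a question of
Cirac, D\"ur, Kraus and Lewenstein~\cite{CDKL}. We also obtain the exact cost per unit
time of all product Hamiltonians and of the XY interaction.}

\tableofcontents

\section{Introduction}

Let $Z$ be the third Pauli matrix and let
\[
U_\theta=\e^{\ii\theta Z\otimes Z}
\]
be the gate generated by the Ising interaction of two qubits, one held by Alice and the
other by Bob. When local operations and classical communication\footnote{LOCC for
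short.} are free, two exchange rates tie a bipartite gate $U$ to entanglement. The
{\sl entangling capacity} $\EG(U)$ is the largest amount of entanglement per use that
can be generated from many uses of $U$. The {\sl entanglement cost} $\EC(U)$ is the
smallest amount per gate with which many copies of $U$ can be implemented with vanishing
error.\footnote{Logarithms are natural and rates are in nats, so that a Bell pair, or
ebit, is worth $\log2$.} Since LOCC cannot create entanglement, $\EG(U)\le\EC(U)$.

The capacity of the Ising interaction is known. By~\cite{BHLS}, $\EG(U)$ is the
supremum of the entanglement gained in one use of $U$, with ancillas allowed, and the
largest instantaneous gain under $Z\otimes Z$ was found in~\cite{DVCLP,CLVV}. These
results give
\begin{equation}
\EG(U_\theta)\le\alpha|\theta|,\qquad
\lim_{\theta\to0}\frac{\EG(U_\theta)}{|\theta|}=\alpha
:=2\max_{0<t<1}\sqrt{t(1-t)}\,\log\frac t{1-t}\approx1.3255,
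\label{capacity}
\end{equation}
that is, about $1.9123$ ebits per unit angle.

One ebit is enough to implement $U_\theta$~\cite{EJPP}. Cirac, D\"ur, Kraus and
Lewenstein~\cite{CDKL} discovered that about $5.9793|\theta|$ ebits suffice on average,
and Ye, Zhang and Guo~\cite{YZG} lowered the constant to $5.6418$. Applications of such
protocols to distributed Hamiltonian simulation are given in~\cite{Berry,FSXZ}. It was
suggested in~\cite{CDKL} that the gap between cost and capacity might close in the
asymptotic limit, so that gates would be reversible resources, as pure states
are~\cite{BBPS}.

Gaps have since been proved for restricted protocols. A full ebit is needed for an exact
single-copy implementation from a resource of Schmidt rank two~\cite{STM,SG}, and
also, asymptotically, for two-round protocols with rapidly vanishing
error~\cite{WSM17,WSM19}. Both bounds fail once the restrictions are lifted; see
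also~\cite{SS} for recent progress on the single-copy problem. The known differences
between $\EG(U)$ and $\EG(U^\ast)$~\cite{HS,LSW} have no bearing on $U_\theta$, which
is locally equivalent to its inverse. For unrestricted protocols we know of no earlier
lower bound on $\EC(U_\theta)$ that exceeds $\EG(U_\theta)$.

We prove that, for $0\le\theta\le\frac\pi4$,
\begin{equation}
\frac\pi8\,\frac{\sin4\theta}{1+\sin2\theta}\le\EC(U_\theta)\le\frac\pi2\,\theta,
\qquad\text{and hence}\qquad
\lim_{\theta\to0}\frac{\EC(U_\theta)}{|\theta|}=\frac\pi2.
\label{main}
\end{equation}
The optimal constant is thus $\pi/(2\log2)\approx2.2662$ ebits. Since
$\frac\pi2>\alpha$, the conversion between entanglement and the Ising interaction is
irreversible. The two bounds in~\eqref{main} come from independent arguments, which we
describe in turn.

The lower bound rests on a decomposition of the mutual information between Bob and a
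reference system into four pieces, each of which obeys the data processing inequality.
Two of them are built from the monotone metrics of Petz~\cite{Petz,LR}. The gate
leaves their sum unchanged, but it transfers an amount $\frac\pi2\theta+O(\theta^2)$
from one to the other, and any such transfer has to be paid for in entanglement.

For the upper bound, Alice and Bob share two rings of harmonic oscillators in their
ground state. They displace the oscillators slightly, according to their inputs, and
pass them across the cut so that the rings turn in opposite directions. A geometric
phase builds up while very little is revealed about the inputs. State
merging~\cite{HOW} then yields an LOCC protocol whose cost is the information revealed.
On both sides we draw on the theory of quantum information complexity~\cite{Tou,LT}.

Section~\ref{sec-abstract} sets up two general schemes, one for lower bounds and one
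for upper bounds. They are put to work in Sections~\ref{sec-lower}
and~\ref{sec-upper}, and the consequences are drawn in Section~\ref{sec-irr}. Each
result is proved in the section where it is stated. The last three sections close with
remarks on the methods and on what is left open.

\section{Two abstract schemes}
\label{sec-abstract}

\subsection{The setting}

Hilbert spaces are finite dimensional unless we say otherwise. We write $S(\cdot)$,
$S(\cdot|\cdot)$, $I(\cdot:\cdot|\cdot)$ and $S(\cdot\|\cdot)$ for the von Neumann
entropy, the conditional entropy, the conditional mutual information and the relative
entropy. The eigenvectors of $Z$ are $|x\rangle$, $x=\pm1$.

Let $V$ be an isometry from a bipartite system $AB$ to another one. An
{\sl $(n,e,\varepsilon)$-simulation} of $V$ is an LOCC protocol with finitely many
rounds that acts on $n$ copies of $AB$ and on $e$ ebits, and whose channel $\Lambda$
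satisfies
\[
\tfrac12\big\|\Lambda-V^{\otimes n}(\,\cdot\,)V^{\ast\otimes n}\big\|_\diamond\le\varepsilon.
\]
In analogy with~\cite{BBCW}, $\EC(V)$ is the infimum of $\limsup_n(e_n\log2)/n$ over
all sequences of $(n,e_n,\varepsilon_n)$-simulations with $\varepsilon_n\to0$. The
number of rounds may grow with $n$ in any way.

$\EC$ vanishes on local isometries and is subadditive under composition. If $Z_1$ and
$Z_2$ are self-adjoint involutions, then
\begin{equation}
\EC(\e^{\ii\theta Z_1\otimes Z_2})\le\EC(U_\theta),
\label{involutions}
\end{equation}
since each party can write the value of its observable coherently into a qubit and
erase it after the gate has acted. In particular, $\EC(U_\theta)$ is even in $\theta$.
The next lemma says that ebits may be borrowed.

\begin{lemma}\label{lem-borrow}
Suppose that, for each $n$, an LOCC protocol starting with $e_n=O(n)$ ebits implements
$V^{\otimes n}$ and returns $e_n'$ ebits, with total error $\varepsilon_n\to0$ in
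diamond norm. Then
\[
\EC(V)\le\limsup_n\frac{(e_n-e_n')_+}{n}\log2.
\]
\end{lemma}
\proof Split $N$ inputs into $m$ blocks of length at most $n=\lceil N/m\rceil$, where
$m=m(N)\to\infty$ so slowly that $n\to\infty$ and $m\varepsilon_n\to0$. Treat the
blocks one after the other, reusing the returned ebits. This takes at most
$e_n+m(e_n-e_n')_+$ ebits, and $e_n=o(N)$.\qed

\subsection{A scheme for lower bounds}

Let $U$ be a unitary on $AB$. Let $R$ be a copy of $AB$, let $\Psi$ be the standard
maximally entangled vector of $R$ and $AB$, and denote by $\varrho_U$ the restriction
of $\Psi_U=(1\otimes U)\Psi$ to $RB$.

We consider real functionals $\cF(\rho_{RD})$ of states whose restriction to $R$ is
maximally mixed, the system $D$ being arbitrary. Such a functional is {\sl monotone} if
it does not increase when a channel is applied to $D$. The mutual information
$I(\rho)=I(R:D)_\rho$ is an example. Our assumption on $\cF$ is

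\begin{quote}{\bf (LB)}
\begin{enumerate}[{\bf (1)}]
\item Both $\cF$ and $I-\cF$ are monotone.
\item For each fixed $D$, $\cF$ is lower semicontinuous.
\end{enumerate}
\end{quote}

\begin{theorem}\label{thm-LB}
If $\cF$ satisfies {\rm (LB)}, then $\EC(U)\ge\cF(\varrho_U)-\cF(\varrho_1)$.
\end{theorem}
\proof Run an $(n,e,\varepsilon)$-simulation on $\Psi^{\otimes n}$. If all discarding
is postponed to the end, then in each round one party performs a measurement with one
Kraus operator per outcome and announces the result. Let $\sA_k$ and $\sB_k$ be all the
systems held by Alice and Bob after round $k$, and let $T_k$ be the transcript. Given
$T_k$, the state of $R^n\sA_k\sB_k$ is pure. Hence
\[
s^A_k:=S(\sA_k|T_k)=S(R^n\sB_k|T_k),\qquad s^B_k:=S(\sB_k|T_k)=S(R^n\sA_k|T_k).
\]
In any round, each of these is the mean entropy of a system that is left untouched. By
concavity, both sequences are non-increasing.

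Put $D_k=\sB_kT_k$ and $R_{<i}=R_1\cdots R_{i-1}$. The $R_i$ are independent, so the
chain rule, used here as in~\cite{Tou}, gives
\[
I_k:=\sum_{i=1}^nI(R_i:R_{<i}D_k)=I(R^n:D_k)=S(R^n)+s_k^B-s_k^A.
\]
Let $F_k$ be the sum over $i$ of the values of $\cF$ on the same states, with $R_i$ in
the role of $R$ and $R_{<i}D_k$ in the role of $D$.

If Bob acts in round $k$, the state of $R^nD_k$ is obtained from that of $R^nD_{k-1}$
by a channel on $D_{k-1}$, and so $F_k\le F_{k-1}$. If Alice acts, the state of
$R^nD_{k-1}$ is obtained from that of $R^nD_k$ by erasing the last message. The
monotonicity of $I-\cF$ then gives
\[
F_k-F_{k-1}\le I_k-I_{k-1}\le s^A_{k-1}-s^A_k.
\]
Thus $F_k+s_k^A$ is non-increasing. Appending or removing an independent system does
not change a monotone functional, so the initial value is
\[
F_0+s_0^A=n\cF(\varrho_1)+n\log\dim A+e\log2.
\]

Let $f$ be the last round and let $A^nB^n$ now denote the output. The state of each
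$R_iB_i$ is within trace distance $\varepsilon$ of $\varrho_U$. By monotonicity and
(LB)(2),
\[
F_f\ge n\big(\cF(\varrho_U)-o(1)\big)
\]
as $\varepsilon\to0$, uniformly in $n$. Next, condition on $T_f=t$ and let
$\varepsilon_t$ be the trace distance between the state of $R^nA^nB^n$ and
$\Psi_U^{\otimes n}$. The latter being pure, the mean of $\varepsilon_t$ is at most
$\sqrt\varepsilon$. Weak monotonicity and the Fannes inequality give
\[
S(\sA_f)_t\ge S(R^nB^n)_t-S(R^nA^nB^n)_t\ge n\log\dim A-C(n\varepsilon_t+1),
\]
where $C$ depends only on $\dim AB$. Averaging over $t$ and comparing with the initial
value, we obtain
\[
\frac{e\log2}n\ge\cF(\varrho_U)-\cF(\varrho_1)-o(1)-C\Big(\sqrt\varepsilon+\frac1n\Big),
\]
which proves the theorem.\qed

\subsection{A scheme for upper bounds}

A {\sl coherent protocol} $\Pi$ uses finitely many registers, which may be separable
infinite dimensional Hilbert spaces. Alice has an input $x=\pm1$ and Bob an input
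$y=\pm1$. Initially Alice holds all the registers, in a fixed unit vector. There follow
finitely many steps of two kinds. In a {\sl local step}, a party applies to the
registers it holds a unitary that depends on its input. In a {\sl message}, some
registers change hands. At the end Bob holds all the registers, in a vector
$\psi^{xy}$. With qubits as inputs, $\Pi$ implements the isometry
\[
V_\Pi|xy\rangle=|xy\rangle\otimes\psi^{xy}.
\]
We say that $\Pi$ {\sl $\delta$-realizes} $U_\theta$ if there is a unit vector $\phi$
with $\|\psi^{xy}-\e^{\ii\theta xy}\phi\|\le\delta$ for all $x,y$. If $\delta=0$, we
say that it {\sl realizes} $U_\theta$.

Let the inputs be classical random variables $X,Y$ with the uniform joint law $P_0$.
The {\sl information cost} of a message $C$ sent to Bob, who already holds the
registers $\sB$, is
\[
I(X:C|Y\sB):=I(X:\sB C|Y)-I(X:\sB|Y).
\]
That of a message sent to Alice is $I(Y:C|X\sA)$. The sum over all messages is denoted
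by $\IC(\Pi)$; compare~\cite{LT}. We shall use the Alicki--Fannes
inequality~\cite{AF,Winter} in the following form: for a bit $X$, $I(X:D)$ is uniformly
continuous in trace norm, with a modulus that does not depend on the possibly infinite
dimensional system $D$.

\begin{theorem}\label{thm-UB}
If $\Pi$ realizes $U_\theta$, then $\EC(U_\theta)\le\IC(\Pi)$.
\end{theorem}

The proof takes three lemmas. If the registers are finite dimensional and $(X,Y)$ has
law $P$, let $c_k(P)$ be the entropy of the $k$-th message conditioned on everything
its receiver holds, that is, $S(C|Y\sB)$ or $S(C|X\sA)$. This is a concave function of
$P$. We first reduce to protocols that satisfy

\begin{quote}{\bf (UB)} The registers are finite dimensional, and $c_k(P)\le c_k(P_0)$
for all $k$ and $P$.
\end{quote}

\begin{lemma}\label{lem-trunc}
Let $\Pi$ realize $U_\theta$ and let $\delta>0$. Then there is a protocol $\Pi'$
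satisfying {\rm (UB)} that $\delta$-realizes $U_\theta$ and has
$\IC(\Pi')\le\IC(\Pi)+\delta$.
\end{lemma}
\proof On each register choose finite rank projections increasing to $1$, and write
$E_l$ for their tensor product over any set of registers. Every unitary of $\Pi$ has
the form $\e^{\ii G}$ with $G$ bounded and self-adjoint. Replace it by
$\e^{\ii E_lGE_l}$, and replace the initial vector by its normalized projection. As
$l\to\infty$, the vectors at all steps converge in norm, and therefore the information
costs converge. So for any $\delta'>0$ there is a finite dimensional protocol $\Pi_1$
that $\delta'$-realizes $U_\theta$ and has $\IC(\Pi_1)\le\IC(\Pi)+\delta'$.

Add two registers in the state $\frac12\sum_r|r\rangle|r\rangle$, where
$r=(r_1,r_2)\in\{\pm1\}^2$. In $\Pi'$, Alice first sends one of them to Bob.
Conditionally on $r$, they run $\Pi_1$ on the inputs $(r_1x,r_2y)$. If $r_1r_2=-1$,
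they use the complex conjugates, in a fixed product basis, of the initial vector and of
all the unitaries. Finally Alice sends her copy of $r$. All four branches approximate
the same phase $\e^{\ii\theta xy}$, so $\Pi'$ also $\delta'$-realizes $U_\theta$.

The first message has no information cost. The messages of $\Pi_1$ keep theirs, because
$r$ is classical for either party while the other holds a copy. The cost of the last
message tends to $0$ with $\delta'$. Thus $\IC(\Pi')\le\IC(\Pi)+\delta$ for small
$\delta'$.

Changing the signs of the inputs changes the vectors of $\Pi'$ only by a relabeling of
$r$ and possibly a complex conjugation. Each $c_k$ is therefore invariant under these
sign changes. Since they average any $P$ to $P_0$, concavity gives (UB).\qed

We recall two results on the smooth max-entropy $H^\varepsilon_{\max}(C|D)$. This is
the minimum of
$H_{\max}(C|D)_{\tilde\rho}=2\log\max_{\sigma_D}\|\tilde\rho^{1/2}(1\otimes\sigma_D)^{1/2}\|_1$
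over the subnormalized states $\tilde\rho$ within purified distance $\varepsilon$ of
the given state.
\begin{enumerate}[{\bf (a)}]
\item {\sl One-shot state merging} \cite[Theorem~5.2 and its proof]{DBWR}. Suppose that
a sender holds $C$ and a receiver holds $D$, in a known state, and that the integer $l$
satisfies
\[
l\log2\ge H_{\max}^{\varepsilon^2/13}(C|D)+4\log(1/\varepsilon)+2\log13.
\]
Then $C$ can be transferred by LOCC, consuming $l$ ebits if $l\ge0$ and producing $-l$
ebits otherwise. The final state, including a purification and the ebits produced, is
within distance $\varepsilon$ of the ideal one.
\item {\sl Asymptotic equipartition} \cite{TCR}. There is a constant $K$, depending
only on $\dim C$, such that for $n\ge K\log(2/\varepsilon^2)$,
\[
H^\varepsilon_{\max}(C^n|D^n)_{\sigma^{\otimes n}}
\le nS(C|D)_\sigma+K\sqrt{n\log(2/\varepsilon^2)}.
\]
\end{enumerate}
Note also that $H^\varepsilon_{\max}$ of a mixture of $M$ states exceeds the largest of
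the $M$ individual values by at most $\log M$. Indeed, $\rho\mapsto\tr\sqrt\rho$ is
subadditive and the fidelity is jointly concave.

\begin{lemma}\label{lem-compress}
If $\Pi$ satisfies {\rm (UB)}, then $\EC(V_\Pi)\le\IC(\Pi)$.
\end{lemma}
\proof For a message sent to Bob,
\[
c_k(P_0)=I(X:C|Y\sB)+S(C|XY\sB).
\]
The last term is the change in the entropy of entanglement of the registers, averaged
over $x,y$. The same holds for messages sent to Alice. This entanglement is unchanged
by local steps and vanishes at the beginning and at the end. Hence
\begin{equation}
\sum_kc_k(P_0)=\IC(\Pi).
\label{telescope}
\end{equation}

Let $\tau_n$ be the uniform mixture of the laws $P^{\otimes n}$, where $P$ runs over
the at most $(n+1)^4$ empirical distributions of $n$ input pairs. Regard $\tau_n$ as a
diagonal density matrix, and run $n$ copies of $\Pi$ on a purification of it. The joint
state of the $k$-th message and its receiver is a mixture of at most $(n+1)^4$ tensor
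powers. By (UB), each has conditional entropy at most $nc_k(P_0)$. By (a) and (b), the
message can be replaced by state merging with error $\exp(-n^{1/3})$, at the net cost
$nc_k(P_0)+o(n)$.

Doing so for all $k$ gives an LOCC protocol $\Lambda$ that starts with $O(n)$ ebits
and, by~\eqref{telescope}, has net cost $n\IC(\Pi)+o(n)$. Let $K_j$ be its Kraus
operators, and let $W$ be the isometry that applies $V_\Pi^{\otimes n}$ and appends the
returned ebits. The infidelity of $\Lambda$ on a purification of an input $\rho$ is
\[
f(\rho)=1-\sum_j|\tr(\rho W^\ast K_j)|^2.
\]
This function is non-negative and concave, and $f(\tau_n)=O(\exp(-n^{1/3}))$.

To pass to arbitrary inputs we use a classical variant of the post-selection
argument of~\cite{CKR}. Consider the group generated by the permutations of the $n$
pairs and by the operators $Z$ on the $2n$ input qubits. For each $g$ in it,
$Wg=g'W$, where $g$ and $g'$ are local unitaries. Let the parties choose $g$ at random
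and apply $g$, then $\Lambda$, then $g'^{-1}$. By concavity, the infidelity on $\rho$
is now at most $f(\bar\rho)$, where $\bar\rho$ is the group average of $\rho$.

The state $\bar\rho$ is diagonal and permutation invariant. The sequences with
empirical distribution $P$ have total $P^{\otimes n}$-probability at least
$(n+1)^{-4}$, and so $\bar\rho\le(n+1)^8\tau_n$. Concavity and positivity of $f$ give
\[
f(\bar\rho)\le(n+1)^8f(\tau_n).
\]
This tends to $0$ uniformly in $\rho$, so the error vanishes in diamond norm.
Lemma~\ref{lem-borrow} completes the proof.\qed

\begin{lemma}\label{lem-correct}
If a finite dimensional protocol $\Pi$ $\delta$-realizes $U_\theta$, then
\[
\EC(U_\theta)\le\EC(V_\Pi)+10\sup_{|\vartheta|\le\delta}\EC(U_\vartheta).
\]
Moreover, $\EC(U_\vartheta)\to0$ as $\vartheta\to0$.
\end{lemma}
\proof The vectors $\psi^{xy}$ and $\phi$ span a space of dimension at most $5$. Choose
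unitaries $W^{xy}$, trivial off this space, with
$W^{xy}\psi^{xy}=\e^{\ii\theta xy}\phi$ and $\|W^{xy}-1\|\le\delta$. A phase or an
$\mathrm{SU}(2)$ rotation in the span of the two vectors will do. Set
$W_x=\sum_y|y\rangle\langle y|\otimes W^{xy}$. Then $W_{-1}^\ast W_{1}=\e^{2\ii G}$,
where $G$ has rank at most $10$ and $\|G\|\le2\delta$. The unitary
\[
\sum_x|x\rangle\langle x|\otimes W_x=(1\otimes W_{-1}\e^{\ii G})\,\e^{\ii Z\otimes G}
\]
turns $V_\Pi$ into $U_\theta\otimes\phi$. Write $G=\sum_jg_jE_j$ with rank one
projections $E_j$. Up to local unitaries, $\e^{\ii Z\otimes G}$ is the product of the
gates $\exp(\frac\ii2g_jZ\otimes(2E_j-1))$. The first claim now follows
from~\eqref{involutions}.

The second claim is contained in~\cite{CDKL}, and we recall the argument. The parties
share $\cos\vartheta|1,1\rangle+\ii\sin\vartheta|{-1},-1\rangle$. Each applies $Z$ to
its input if its share is $-1$, and then measures the share in the conjugate basis.
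This implements $U_{\pm\vartheta}$, with a known and uniformly random sign. A wrong
sign is repaired by $U_{2\vartheta}$. Entanglement dilution~\cite{BBPS} and the law of
large numbers give
\[
\EC(U_\vartheta)\le h_2(\sin^2\vartheta)+\tfrac12\EC(U_{2\vartheta}),
\]
where $h_2$ is the binary entropy. Teleportation gives $\EC(U_\vartheta)\le2\log2$, and
it remains to take the $\limsup$ as $\vartheta\to0$.\qed

\noindent{\bf Proof of Theorem~\ref{thm-UB}.} Apply Lemmas~\ref{lem-compress}
and~\ref{lem-correct} to the protocol $\Pi'$ of Lemma~\ref{lem-trunc}, and let
$\delta\to0$.\qed

\section{A decomposition of the mutual information}
\label{sec-lower}

\subsection{Monotone quadratic forms}

The material of this subsection is standard; see~\cite{Petz,LR}. For a state $\rho$, an
operator $O$ and $0<s<1$, let
\begin{equation}
\|O\|_{\rho,s}^2=s\tr(\rho\,O^\ast O)+(1-s)\tr(\rho\,OO^\ast).
\label{s-norm}
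\end{equation}
The dual quadratic form is
\begin{equation}
\cQ_s(\rho,\tau)=\sup_O\Big(2\operatorname{Re}\tr(O^\ast\tau)-\|O\|_{\rho,s}^2\Big)
=\sum_{i,j}\frac{|\tau_{ij}|^2}{(1-s)p_i+sp_j}.
\label{Q}
\end{equation}
Here the $p_i$ are the eigenvalues of $\rho$, matrix elements refer to its eigenbasis,
and $0/0=0$.

As a supremum of continuous functions, $\cQ_s$ is lower semicontinuous. For a channel
$\Lambda$, the Schwarz inequality gives
$\|\Lambda^\ast(O)\|_{\rho,s}\le\|O\|_{\Lambda(\rho),s}$, whence
\begin{equation}
\cQ_s(\Lambda(\rho),\Lambda(\tau))\le\cQ_s(\rho,\tau).
\label{Q-mono}
\end{equation}
Finally, if $\rho+t\tau$ is a state for all small real $t$, then
\begin{equation}
-\frac{\dd^2}{\dd t^2}S(\rho+t\tau)\Big|_{t=0}
=\sum_{i,j}|\tau_{ij}|^2\,\frac{\log p_i-\log p_j}{p_i-p_j}
=\int_0^1\cQ_s(\rho,\tau)\,\dd s,
\label{hessian}
\end{equation}
where the sum is restricted to the support of $\rho$, and the quotient is $1/p_i$ when
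$p_i=p_j$.

\subsection{The two functionals}

In this section $R=XY$ consists of two qubits, the references of $A$ and $B$. Let
$\rho$ be a state of $XYD$ whose restriction to $XY$ is maximally mixed. For
$\xi,\eta\in[-1,1]$ we define a state of $YD$ by
\[
\rho(\xi,\eta)=(1+\eta Z_Y)^{1/2}\,\tr_X\!\big((1+\xi Z_X)\rho\big)\,(1+\eta Z_Y)^{1/2}.
\]
For $|\eta|<1$ we set
\[
\beta=Z_Y(1+\eta Z_Y)^{-1}=\frac{Z_Y-\eta}{1-\eta^2},\qquad
\tau_\pm=\partial_\xi\rho(\xi,\eta)\pm\ii\sqrt{s(1-s)}\,[\beta,\rho(\xi,\eta)].
\]
Let $\Diamond=\{(\xi,\eta):|\xi|+|\eta|<1\}$. Our functionals are
\begin{equation}
\cF_\pm(\rho)=\frac18\int_\Diamond\int_0^1
\cQ_s\big(\rho(\xi,\eta),\tau_\pm\big)\,\dd s\,\dd\xi\,\dd\eta.
\label{F}
\end{equation}
A channel on $D$ commutes with all the operations on $X$ and $Y$ used above, so
$\cF_\pm$ are monotone by~\eqref{Q-mono}. They are lower semicontinuous by Fatou's
lemma.

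We write $\hat X$ and $\hat Y$ for the outcomes of measuring $Z_X$ and $Z_Y$, and put
$\hat\rho=\frac12(\rho+Z_X\rho Z_X)$.

\begin{proposition}\label{prop-sum}
One has
\begin{equation}
\cF_+(\rho)+\cF_-(\rho)=S(D|\hat Y)-S(YD|\hat X)+\log2,
\label{sum-rule}
\end{equation}
and consequently
\begin{equation}
I(XY:D)=\cF_+(\rho)+\cF_-(\rho)+I(\hat Y:D)+S(\rho\|\hat\rho).
\label{four-pieces}
\end{equation}
In particular, $\cF_+$ satisfies {\rm (LB)}.
\end{proposition}
\proof The function $h(\xi,\eta)=S(\rho(\xi,\eta))$ is continuous on $[-1,1]^2$. It is
smooth in the interior, where $\rho(\xi,\eta)$ has constant rank. Fix an interior point
and write $\sigma=\rho(\xi,\eta)$. Since $\sigma$ is affine in $\xi$, \eqref{hessian}
gives
\[
-\partial_\xi^2h=\int_0^1\cQ_s(\sigma,\partial_\xi\sigma)\,\dd s.
\]
The state $\rho(\xi,\eta+t)=(1+t\beta)^{1/2}\sigma(1+t\beta)^{1/2}$ has the same
spectrum as $\sigma+t\sigma^{1/2}\beta\sigma^{1/2}$, and so
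\[
-\partial_\eta^2h=\int_0^1\cQ_s(\sigma,\sigma^{1/2}\beta\sigma^{1/2})\,\dd s.
\]
Inserting the identity
\[
pp'+s(1-s)(p-p')^2=\big((1-s)p+sp'\big)\big(sp+(1-s)p'\big)
\]
into~\eqref{Q}, we find a relation familiar from the theory of skew
information~\cite{Hansen}:
\[
\cQ_s(\sigma,\sigma^{1/2}\beta\sigma^{1/2})+s(1-s)\,\cQ_s(\sigma,[\beta,\sigma])
=\tr(\sigma\beta^2)=\frac1{1-\eta^2}.
\]
The parallelogram law now yields
\begin{equation}
\frac18\int_0^1\big(\cQ_s(\sigma,\tau_+)+\cQ_s(\sigma,\tau_-)\big)\,\dd s
=\frac14\Big(\partial_\eta^2h-\partial_\xi^2h+\frac1{1-\eta^2}\Big).
\label{wave}
\end{equation}

The sides of $\Diamond$ are characteristics of the wave operator. Passing to the
coordinates $\eta\pm\xi$, we get, for $0<r<1$,
\[
\int_{r\Diamond}(\partial_\eta^2h-\partial_\xi^2h)\,\dd\xi\,\dd\eta
=2\big(h(0,r)+h(0,-r)-h(r,0)-h(-r,0)\big).
\]
Also, $\int_\Diamond(1-\eta^2)^{-1}\dd\xi\,\dd\eta=4\log2$. The left-hand side
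of~\eqref{wave} is non-negative, so we may let $r\uparrow1$ by monotone convergence.
Since
\[
\tfrac12\big(h(0,1)+h(0,-1)\big)=S(D|\hat Y),\qquad
\tfrac12\big(h(1,0)+h(-1,0)\big)=S(YD|\hat X),
\]
this proves~\eqref{sum-rule}, and with it the finiteness of $\cF_\pm$.

To get~\eqref{four-pieces}, add to~\eqref{sum-rule} the two relations
\[
I(\hat Y:D)=S(D)-S(D|\hat Y),\qquad
S(\rho\|\hat\rho)=\log2+S(YD|\hat X)-S(XYD).
\]
All four terms on the right-hand side of~\eqref{four-pieces} are monotone, which gives
(LB)(1).\qed

\subsection{The lower bound}

\begin{theorem}\label{thm-lower}
For $0\le\theta\le\frac\pi4$,
\[
\EC(U_\theta)\ge L(\theta):=\frac{\pi\sin4\theta}{16}\int_\Diamond
\frac{\dd\xi\,\dd\eta}{1+\sqrt{(1-\xi^2)(1-\eta^2)}\,\sin2\theta}
\ge\frac\pi8\,\frac{\sin4\theta}{1+\sin2\theta}.
\]
\end{theorem}
\proof We evaluate $\cF_\pm$ at $\rho=\varrho_{U_\theta}$, the restriction to $XYB$ of
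$\frac12\sum_{x,y}\e^{\ii\theta xy}|xy\rangle_{XY}|xy\rangle_{AB}$. Here
$S(B|\hat Y)=S(YB|\hat X)=0$, so $\cF_++\cF_-=\log2$ by~\eqref{sum-rule}.

The states $\rho(\xi,\eta)$ live on the two-dimensional span of the vectors
$|yy\rangle_{YB}$. Let $\vec\sigma$ be the Pauli matrices of this space and let
$c=\sqrt{1-\eta^2}$. Then
\begin{align*}
\rho(\xi,\eta)&=\tfrac12(1+\vec r\cdot\vec\sigma),
&\vec r&=(c\cos2\theta,\,-c\,\xi\sin2\theta,\,\eta),\\
\ii[\beta,\rho(\xi,\eta)]&=\tfrac12\,\vec w\cdot\vec\sigma,
&\vec w&=2c^{-2}(r_2,\,-r_1,\,0).
\end{align*}
It follows that
\[
\vec w\cdot\vec r=0,\qquad\vec w\cdot\partial_\xi\vec r=\sin4\theta,\qquad
1-|\vec r\,|^2=(1-\xi^2)(1-\eta^2)\sin^22\theta.
\]
By the first relation, $\tau_+$ and $\tau_-$ have the same diagonal part in the
eigenbasis of $\rho(\xi,\eta)$. An off-diagonal part $\frac12\vec v\cdot\vec\sigma$
contributes $|\vec v\,|^2/(1-(1-2s)^2|\vec r\,|^2)$ to~\eqref{Q}. Hence
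\[
\int_0^1\Big(\cQ_s(\rho(\xi,\eta),\tau_+)-\cQ_s(\rho(\xi,\eta),\tau_-)\Big)\dd s
=\int_0^1\frac{4\sqrt{s(1-s)}\,\sin4\theta}{1-(1-2s)^2|\vec r\,|^2}\,\dd s
=\frac{\pi\sin4\theta}{1+\sqrt{1-|\vec r\,|^2}}.
\]
Thus $\cF_+-\cF_-=2L(\theta)$, and
\[
\cF_+(\varrho_{U_\theta})=\tfrac12\log2+L(\theta).
\]
Since $L(0)=0$, the first inequality follows from Theorem~\ref{thm-LB} and
Proposition~\ref{prop-sum}. The second holds because $\Diamond$ has area $2$.\qed

\subsection{Remarks}

{\bf 1. On the error criterion.} The proof of Theorem~\ref{thm-LB} tests the protocol
on the single input $\Psi^{\otimes n}$. Theorem~\ref{thm-lower} therefore holds under
the weaker requirement that the error vanish on this input alone. No rate of
convergence is needed, and no bound on the number of rounds or on the amount of
classical communication.

\medskip\noindent
{\bf 2. On the choice of $\cF$.} The Holevo information between $D$ and the outcome of
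a rank one measurement on $R$ also satisfies (LB). With this choice,
Theorem~\ref{thm-LB} only registers the mean change in the entanglement of pure inputs,
which is at most $\alpha|\theta|$. The functionals~\eqref{F} register in addition a
cross term between two variations of Bob's state: the one caused by biasing Alice's
input, and the rotation generated by his own input. This term is odd in $\theta$ and
cancels in the entropies~\eqref{sum-rule}.

\section{The harmonic ring protocol}
\label{sec-upper}

\subsection{Gaussian states}

Consider finitely many oscillators, with canonical operators
$(r_i)=(q_1,p_1,q_2,p_2,\ldots)$ and $[r_i,r_j]=\ii\Sigma_{ij}$. Let $\rho$ be a
centered Gaussian state with covariance matrix $\gamma$. For $O=\sum_i\zeta_ir_i$ with
complex coefficients, the form~\eqref{s-norm} becomes
\[
\|O\|_{\rho,s}^2=\zeta^\ast\Gamma_s\zeta,\qquad
\Gamma_s=\gamma+\ii(s-\tfrac12)\Sigma\ge2\min(s,1-s)\,\gamma.
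\]
For a real phase space vector $d$, let
\[
G_s(d)=d^{\mathsf T}\Gamma_s^{-1}d
=\sup_{\zeta\neq0}\frac{|\sum_i\zeta_id_i|^2}{\zeta^\ast\Gamma_s\zeta}.
\]
This quantity is additive over independent systems, and
\begin{equation}
G_s(d)\le\frac{G_{1/2}(d)}{2\min(s,1-s)}.
\label{domination}
\end{equation}

\begin{lemma}\label{lem-gauss}
Split the oscillators into two sets $\sB$ and $C$, and displace $\rho$ by $Xd$, where
$X=\pm1$ is uniform. If $G_s^\sB$ is defined from the restrictions of $\rho$ and $d$ to
$\sB$, then
\[
I(X:C|\sB)\le\frac12\int_0^1\log\frac{1+G_s(d)}{1+G^\sB_s(d)}\,\dd s.
\]
\end{lemma}
\proof If $\nu_j\ge\frac12$ are the symplectic eigenvalues of $\gamma$, then
$\det\Gamma_s=\prod_j(\nu_j^2-(s-\frac12)^2)$. Hence
\[
\frac12\int_0^1\log\det\Gamma_s\,\dd s=\sum_j\int_{\nu_j-1/2}^{\nu_j+1/2}\log t\,\dd t,
\]
which is $S(\rho)$ minus the number of oscillators. Let $\bar\rho$ be the mean of the
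two displaced states, and let $\tilde\rho$ be the centered Gaussian state with the same
covariance $\gamma+dd^{\mathsf T}$. Then
$S(\tilde\rho)-S(\bar\rho)=S(\bar\rho\|\tilde\rho)$; see~\cite{HSH,EW}. Since
$\det(\Gamma_s+dd^{\mathsf T})=(1+G_s(d))\det\Gamma_s$, we obtain
\[
I(X:\sB C)=S(\bar\rho)-S(\rho)
=\frac12\int_0^1\log(1+G_s(d))\,\dd s-S(\bar\rho\|\tilde\rho).
\]
Subtract the same formula for $\sB$ and use the monotonicity of relative entropy.\qed

\subsection{The ring}

A {\sl ring} consists of $2N$ oscillators, $N\ge2$. We label them by $j\in\mathbb Z$,
with the antiperiodic convention $q_{j+2N}=-q_j$, $p_{j+2N}=-p_j$. Sums over $j$ run
over one period. Let $\chi$ be the ground state of
\[
\frac12\sum_j\big(p_j^2+(q_{j+1}-q_j)^2\big).
\]
It is a centered Gaussian state, invariant under translations and reflections of the
labels. The normal modes are indexed by the roots of $z^{2N}=-1$ and have frequencies
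$|1-z|$.

For complex coefficients $f_j,g_j$, write $q(f)=\sum_jf_jq_j$, $p(g)=\sum_jg_jp_j$ and
$f(z)=\sum_jf_jz^j$. Expansion in normal modes gives, for $O=q(f)+p(g)$,
\begin{equation}
\|O\chi\|^2=\frac1{4N}\sum_{z^{2N}=-1}\frac{\big|f(z)+\ii|1-z|g(z)\big|^2}{|1-z|}.
\label{two-point}
\end{equation}
The same formula with $-\ii$ in place of $\ii$ gives $\|O^\ast\chi\|^2$.

Fix $0<\lambda<1$ and restrict $\chi$ to the arc $\{0,\ldots,l-1\}$. We denote by
$G_s^q(N,l)$ the value of $G_s$ on the displacement $q_j\mapsto q_j+\lambda^j$ of this
arc, and by $G_s^p(N,l)$ its value on the displacement $p_j\mapsto p_j+\lambda^j$.

\begin{lemma}\label{lem-szego}
Let $0<s<1$. As $N\to\infty$ with $|l-N|\le1$, $G_s^q(N,l)$ and $G_s^p(N,l)$ converge
to limits $G_s^q$ and $G_s^p$ that do not depend on the choice of $l$. These satisfy
\[
G_s^q\le\frac1{\lambda(1+\lambda)\sqrt{s(1-s)}},\qquad
G_s^p\le\frac1{(1-\lambda)^2(1+\lambda)\sqrt{s(1-s)}}.
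\]
\end{lemma}
\proof The problem reduces to an extremal problem of Szeg\H{o} type. For $f,g$
supported in the arc, consider the polynomial
\[
P(w)=wf(w^2)-(1-w^2)g(w^2),\qquad\deg P\le2N+2.
\]
If $z=w^2$ with $|w|=1$ and $\operatorname{Im}w>0$, then $\ii|1-z|=w-w^{-1}$, and so
$|P(\pm w)|=\big|f(z)\pm\ii|1-z|g(z)\big|$.

Let $\mu$ be the normalized arc length on the unit circle, and let $\mu_N$ be the
uniform probability measure on the roots of $w^{4N}=-1$. On the unit disk define
\[
F(w)=\frac{(s(1-s))^{1/4}}{(1-w^2)^{1/2}}\Big(\frac{1+w}{1-w}\Big)^{\ii\kappa},\qquad
\kappa=\frac1{2\pi}\log\frac{1-s}s.
\]
The function $|1-w^2||F(w)|^2$ equals $s$ on the upper half circle, $1-s$ on the lower
one, and $\sqrt{s(1-s)}$ on $(-1,1)$. Throughout the disk it lies between $s$ and
$1-s$. By~\eqref{two-point},
\[
\|O\|_{\chi,s}^2=\int|FP|^2\,\dd\mu_N=:\|P\|_N^2.
\]

Put $t=\sqrt\lambda$. Both $f(\lambda)$ and $g(\lambda)$ have the form
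$\ell(P)=c_+P(t)+c_-P(-t)$ with $|c_\pm|=c$. Here $c=1/(2t)$ for $f(\lambda)$, and
$c=1/(2(1-\lambda))$ for $g(\lambda)$. In either case we have to study
$M_N=\sup_P|\ell(P)|/\|P\|_N$. Let
\[
k(w)=\sum_\pm\overline{\Big(\frac{c_\pm}{F(\pm t)}\Big)}\,\frac1{1\mp tw}.
\]
Its norm in $L^2(\mu)$ satisfies
\[
\|k\|^2\le\frac{c^2(1-\lambda)}{\sqrt{s(1-s)}}\Big(\frac2{1-\lambda}+\frac2{1+\lambda}\Big)
=\frac{4c^2}{(1+\lambda)\sqrt{s(1-s)}}.
\]
It is therefore enough to show that $M_N\to\|k\|$.

Any fixed polynomial $P$ divisible by $1-w^2$ is admissible for large $N$. For such $P$
the function $|FP|^2$ is continuous on the circle, so $\|P\|_N\to\|FP\|$. By Cauchy's
formula, $\ell(P)=\langle k,FP\rangle$. Since $(1-w^2)F$ is an outer function, the
functions $FP$ are dense in the Hardy space $H^2$ by Beurling's theorem~\cite{Koosis}.
Hence $\liminf M_N\ge\|k\|$.

For the opposite inequality, let $0<r<1$ and $F_r(w)=F(rw)$. Define $k_r$ as $k$, with
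$F_r$ in place of $F$, and put $\varphi=\overline{k_r}F_r$. Then
$\ell(P)=\int\varphi P\,\dd\mu$ for every polynomial $P$. The moments
$\int w^n\dd\mu_N$ vanish unless $4N$ divides $n$. In terms of Fourier coefficients,
this gives for $\deg P\le2N+2$
\[
\Big|\ell(P)-\int\varphi P\,\dd\mu_N\Big|
\le\max_n|\hat P(n)|\sum_{|j|\ge2N-2}|\hat\varphi(j)|=o(1)\,\|P\|_N.
\]
In the last step we used the smoothness of $\varphi$, the inequality
$|\hat P(n)|^2\le\int|P|^2\dd\mu_N$, and the fact that $|F|$ is bounded below. The
function $|F|^{-2}$ is continuous on the circle, so the Cauchy--Schwarz inequality
yields
\[
\limsup_NM_N^2\le\int|k_r|^2\,\frac{|F_r|^2}{|F|^2}\,\dd\mu.
\]
On the circle $|1-w^2|\le2|1-r^2w^2|$, so $|F_r/F|$ is bounded uniformly in $r$. By
dominated convergence, the right-hand side tends to $\|k\|^2$ as $r\uparrow1$.\qed

\subsection{The upper bound}

\begin{theorem}\label{thm-upper}
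For all $\theta>0$ and $\delta>0$ there is a coherent protocol $\Pi$ that realizes
$U_\theta$ and has $\IC(\Pi)\le\frac\pi2\theta+\delta$. Consequently,
$\EC(U_\theta)\le\frac\pi2|\theta|$ for all real $\theta$.
\end{theorem}

The second assertion follows from the first and Theorem~\ref{thm-UB}. We now construct
$\Pi$.

The registers are the oscillators of two rings, initially in the state
$\chi\otimes\chi$. Whenever a message is sent, their vector has the form
\begin{equation}
\e^{\ii\varphi xy}\,\e^{\ii yq(v)}\,\e^{-\ii xp(u)}\,\chi\otimes\chi.
\label{form}
\end{equation}
Here $\varphi\in\rr$, and $u,v$ are antiperiodic sequences in $\rr^2$, with one
component for each ring. Thus the positions are displaced by $xu$ and the momenta by
$yv$. The following moves require only local steps.
\begin{enumerate}[{\bf (1)}]
\item Bob may change $v$ in any way on the oscillators he holds. This does not affect
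$\varphi$.
\item Alice may add to $u$ any $u'$ supported on the oscillators she holds. By the Weyl
relations, this subtracts $\sum_ju_j'\cdot v_j$ from $\varphi$.
\item The labels of either ring may be translated.
\item If Alice holds the same sites in both rings, the parties may apply one and the
same rotation of $\rr^2$ at every site. This preserves $\chi\otimes\chi$ and $\varphi$,
and rotates $u$ and $v$.
\end{enumerate}
All these moves preserve the quantity
\[
\Theta=\varphi+\sum uv,
\]
where the sum runs over the oscillators held by Alice. Sending an oscillator to Alice
adds its product $uv$ to $\Theta$, and sending it to Bob subtracts this product.

For $\ba,\bb\in\rr^2$, we say that the rings are in {\sl configuration} $[\ba,\bb]$ if,
in both of them, Alice holds the sites $-N,\ldots,-1$, Bob holds the sites
$0,\ldots,N-1$, and
\[
u_j=\lambda^j\ba,\qquad v_{-1-j}=\lambda^j\bb\qquad(0\le j<N).
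\]
The remaining values of $u$ and $v$ can be adjusted by (1) and (2).

Let $a,b>0$, and fix
\[
\ba=(\lambda a,\,a),\qquad\bb=(-b,\,\lambda b).
\]
A {\sl cycle} starts in configuration $[\ba,\bb]$ and consists of the four messages in
the chart below. Before each message the sender adjusts the oscillator to be sent, by
(1) or (2), so that its values are the ones listed.

\begin{center}
\begin{tabular}{ccccccc}
\toprule
message & ring & site $j$ & receiver & $u_j$ & $v_j$ & change of $\Theta$\\
\midrule
1 & 1 & $-1$ & Bob & $a$ & $-b$ & $ab$\\
2 & 1 & $N-1$ & Alice & $\lambda^Na$ & $\lambda^Nb$ & $\lambda^{2N}ab$\\
3 & 2 & $0$ & Alice & $a$ & $b$ & $ab$\\
4 & 2 & $-N$ & Bob & $-\lambda^Na$ & $\lambda^Nb$ & $\lambda^{2N}ab$\\
\bottomrule
\end{tabular}
\end{center}

\begin{lemma}\label{lem-cycle}
\begin{enumerate}[{\bf (1)}]
\item A cycle increases $\Theta$ by $2ab(1+\lambda^{2N})$. After it, the configuration
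$[\ba,\bb]$ can be restored by local steps.
\item Suppose that $a/\sqrt\lambda=b/(1-\lambda)$ and that $ab$ converges to $c$ as
$N\to\infty$. Then the $\limsup$ of the information cost of a cycle is at most
$\pi c/\sqrt\lambda$.
\end{enumerate}
\end{lemma}
\proof {\bf (1)} The change of $\Theta$ is read off the chart. After the cycle, Bob
holds the sites $-1,\ldots,N-2$ of ring 1 and $1,\ldots,N$ of ring 2. Taking
antiperiodicity into account, we have for $0\le j<N$
\begin{align*}
u_{-1+j}&=\lambda^ja,&v_{-2-j}&=-\lambda^{j+1}b&&\text{on ring 1},\\
u_{1+j}&=\lambda^{j+1}a,&v_{-j}&=\lambda^jb&&\text{on ring 2}.
\end{align*}
After a translation of the labels, this is the configuration $[\ba',\bb']$ with
$\ba'=(a,\lambda a)$ and $\bb'=(-\lambda b,b)$. If $J$ is the rotation by $\frac\pi2$,
then $\bb=\frac baJ\ba$ and $\bb'=\frac baJ\ba'$. Since $|\ba'|=|\ba|$, a single
rotation takes $\ba'$ to $\ba$ and $\bb'$ to $\bb$.

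\medskip\noindent{\bf (2)} Consider a message sent to Bob. Given $y$, the momentum
displacement in~\eqref{form} is a fixed product of one-oscillator unitaries, and does
not affect the cost. So Lemma~\ref{lem-gauss} applies, with $d$ the position
displacement $u$. For a message sent to Alice it applies in the same way, with $d$ the
momentum displacement $v$.

Before and after each message, the receiver holds in each ring an arc of length $N-1$,
$N$ or $N+1$, along which $d$ decays geometrically with ratio $\lambda$. By
Lemma~\ref{lem-szego} and the symmetries of $\chi$, the limit of the receiver's $G_s$
depends only on the leading terms of these two geometric sequences. Messages 2 and 4
leave the leading terms unchanged. Message 1 raises one of them from $\lambda a$ to
$a$, and message 3 raises one from $\lambda b$ to $b$.

The function $\log\min(s,1-s)$ is integrable, so by~\eqref{domination} we may pass to
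the limit under the integral in Lemma~\ref{lem-gauss}. We then use
$\log\frac{1+G'}{1+G}\le G'-G$, valid for $G'\ge G\ge0$. With $a,b$ now standing for
their limits, the $\limsup$ of the cost is at most
\[
\frac{1-\lambda^2}2\int_0^1\big(a^2G_s^q+b^2G_s^p\big)\,\dd s
\le\frac{\pi(1-\lambda)}2\Big(\frac{a^2}\lambda+\frac{b^2}{(1-\lambda)^2}\Big)
=\frac{\pi c}{\sqrt\lambda},
\]
where we used $\int_0^1(s(1-s))^{-1/2}\dd s=\pi$.\qed

\noindent{\bf Proof of Theorem~\ref{thm-upper}.} For $m\ge1$, determine $a,b>0$ by
\[
\frac a{\sqrt\lambda}=\frac b{1-\lambda},\qquad2m\,ab\,(1+\lambda^{2N})=\theta.
\]
Define $u^0$ and $v^0$ by
\[
u^0_j=\lambda^j\ba,\qquad u^0_{-1-j}=0,\qquad
v^0_{-1-j}=-v^0_j=\lambda^j\bb\qquad(0\le j<N).
\]
The protocol has three stages.

First, Alice sets $u=u^0$ and sends everything to Bob. He sets $v=v^0$ and returns the
sites $-N,\ldots,-1$. The configuration is now $[\ba,\bb]$, and $\Theta=0$.

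Second, they perform $m$ cycles, restoring the configuration after each. Then
$\Theta=\theta$. By local steps they reset $u=u^0$ and $v=v^0$. As $u^0$ vanishes on
Alice's sites, $\varphi=\theta$.

Third, Alice sends her sites to Bob. He sets $v=0$ and sends everything to her. She
sets $u=0$ and sends everything back. The final vector is
$\e^{\ii\theta xy}\chi\otimes\chi$, so the protocol realizes $U_\theta$.

It remains to bound the cost of the five messages of the first and third stages. When
they are sent, the vector of the registers is, up to a phase, within
\[
\|q(v^0)\chi\otimes\chi\|+\|p(u^0)\chi\otimes\chi\|
\]
of $\chi\otimes\chi$. For $|z|=1$,
\[
|u^0(z)|\le\frac{|\ba|}{1-\lambda},\qquad
|v^0(z)|\le|\bb|\,|1-z|\sum_{j\ge0}(2j+1)\lambda^j.
\]
By~\eqref{two-point}, this distance is therefore $O(m^{-1/2})$ for fixed $\lambda$,
uniformly in $N$. By the Alicki--Fannes inequality, the five messages cost at most some
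$\epsilon_m$ that does not depend on $N$ and tends to $0$ as $m\to\infty$. Since
$ab\to\theta/(2m)$, Lemma~\ref{lem-cycle}(2) gives
\[
\limsup_{N\to\infty}\IC(\Pi)\le\frac{\pi\theta}{2\sqrt\lambda}+\epsilon_m.
\]
We conclude by choosing $\lambda$ close to $1$, then $m$ large, and then $N$ large.\qed

\subsection{Remarks}

{\bf 1. On the mediator.} Producing an Ising phase by driving a bosonic mode around a
loop is the idea behind geometric phase gates~\cite{SM}. A single mode in a pure state
is too revealing for our purpose. Displacements of size $a$ then give a phase of order
$a^2$, at an information cost of order $a^2\log(1/a)$. The entanglement of $\chi$
removes the logarithm. The choice of a massless chain is modeled on the relative
entropy of coherent states of a chiral field on a half-line~\cite{Longo}.

\medskip\noindent
{\bf 2. On the number of rounds.} To come within a fixed $\delta$ of the rate
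$\frac\pi2\theta$, our protocol uses finitely many messages, but their number diverges
as $\delta\to0$. The same happens for the optimal classical protocols for the AND
function~\cite{MI,BGPW}. We have not determined the best rate for a given number of
rounds.

\section{Irreversibility}
\label{sec-irr}

\subsection{Cost versus capacity}

For a self-adjoint matrix $H$, let $\Delta(H)$ be the difference between its largest
and smallest eigenvalues. The Pauli matrices are $\sigma_1$, $\sigma_2$ and
$\sigma_3=Z$.

\begin{theorem}\label{thm-main}
\begin{enumerate}[{\bf (1)}]
\item $\EC(U_\theta)=\frac\pi2|\theta|+O(\theta^2)$ as $\theta\to0$.
\item $\EC(U_\theta)>\EG(U_\theta)$ for $0<|\theta|\le0.08$, and
\[
\lim_{\theta\to0}\frac{\EC(U_\theta)}{\EG(U_\theta)}=\frac\pi{2\alpha}\approx1.185.
\]
\item For every product Hamiltonian $H=H_A\otimes H_B$,
\[
\lim_{t\downarrow0}\frac{\EC(\e^{\ii tH})}t=\frac\pi8\,\Delta(H_A)\Delta(H_B).
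\]
\item If $H=\sum_{j=1}^3\mu_j\,\sigma_j\otimes\sigma_j$ with $\mu_1\ge\mu_2\ge|\mu_3|$,
then, as $t\downarrow0$,
\[
\frac\pi2(\mu_1+\mu_2)-O(t)\le\frac{\EC(\e^{\ii tH})}t\le\frac\pi2(\mu_1+\mu_2+|\mu_3|).
\]
In particular, for the {\rm XY} interaction, $\mu_3=0$, the limit is
$\frac\pi2(\mu_1+\mu_2)$.
\end{enumerate}
\end{theorem}
\proof {\bf (1)} Combine Theorems~\ref{thm-lower} and~\ref{thm-upper}.

\medskip\noindent{\bf (2)} For $0<\theta\le0.08$, Theorem~\ref{thm-lower} gives
\[
\frac{\EC(U_\theta)}\theta\ge\frac\pi2\,\frac{1-\frac83\theta^2}{1+2\theta}>1.33>\alpha.
\]
Both claims now follow from (1) and~\eqref{capacity}.

\medskip\noindent{\bf (3)} Put $\theta=t\Delta(H_A)\Delta(H_B)/4$. Adding constants to
$H_A$ and $H_B$ changes $\e^{\ii tH}$ only by local unitaries. We may thus assume that
the extreme eigenvalues of each factor are opposite. On the span of the corresponding
eigenvectors, $\e^{\ii tH}$ acts as $U_\theta$, and so
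$\EC(\e^{\ii tH})\ge\EC(U_\theta)$.

A point of a cube is a convex combination of its vertices. Hence
$tH=\theta\sum_ip_i\,Z_i\otimes Z_i'$, where $(p_i)$ is a probability vector and the
involutions $Z_i$, $Z_i'$ are diagonal in fixed eigenbases of $H_A$ and $H_B$. The
terms commute, so~\eqref{involutions} and Theorem~\ref{thm-upper} give
$\EC(\e^{\ii tH})\le\frac\pi2\theta$. Now apply (1).

\medskip\noindent{\bf (4)} The three terms of $H$ commute, which gives the upper bound.
For the lower bound we use the catalysis of Vidal and Cirac~\cite{VC}. Give each party
a second qubit. A local swap and a local controlled-$Z$ gate conjugate $H$ into
\[
(Z\otimes Z)(\mu_1\,\sigma_1'\otimes\sigma_1'+\mu_2\,\sigma_2'\otimes\sigma_2')
+\mu_3\,\sigma_3'\otimes\sigma_3',
\]
where the primes refer to the added qubits. Put these qubits in the Bell state with
$\sigma_1'\otimes\sigma_1'=\sigma_2'\otimes\sigma_2'=1$. Then $\e^{\ii tH}$ implements
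$U_{t(\mu_1+\mu_2)}$ up to a phase, and returns the Bell pair intact. By
Lemma~\ref{lem-borrow}, $\EC(\e^{\ii tH})\ge\EC(U_{t(\mu_1+\mu_2)})$, and (1)
applies.\qed

\subsection{Remarks}

{\bf 1. On the size of the loss.} The entangling capacities per unit time of the
product Hamiltonians and of the XY interaction are
$\frac\alpha4\Delta(H_A)\Delta(H_B)$ and $\alpha(\mu_1+\mu_2)$~\cite{CLV,CLVV}. For all
of them, converting entanglement into interaction time and back therefore recovers at
best the fraction $2\alpha/\pi\approx0.844$.

\medskip\noindent
{\bf 2. On large angles.} The bounds~\eqref{main} agree only to first order in
$\theta$. The lower one vanishes at $\theta=\frac\pi4$, where cost and capacity both
equal one ebit. We do not know the exact value of $\EC(U_\theta)$ for
$0<\theta<\frac\pi4$, nor whether it exceeds the capacity on this whole interval.

\medskip\noindent
{\bf 3. On other interactions.} For the Heisenberg interaction,
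$\mu_1=\mu_2=\mu_3=1$, Theorem~\ref{thm-main}(4) places the cost per unit time between
$\pi$ and $\frac{3\pi}2$. Theorem~\ref{thm-LB} applies to every gate, but the
decomposition~\eqref{four-pieces} uses only one observable on each side. A version for
several non-commuting observables would be the natural next step.

\end{document}
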